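\documentclass{article}

\usepackage{amsmath, amssymb, latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Rk}{{\mathcal R}}
\newcommand{\Sk}{{\mathcal S}}
\newcommand{\Ek}{{\mathcal E}}
\newcommand{\Mk}{{\mathcal M}}
\newcommand{\Nk}{{\mathcal N}}
\newcommand{\Fk}{{\mathcal F}}
\newcommand{\Tk}{{\mathcal T}}
\newcommand{\Uk}{{\mathcal U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lam}{\Lambda}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\countnow}{\refstepcounter{theorem}{\bf\thetheorem.} }
\newcommand{\mydefinition}{\medskip{\bf Definition }\countnow}
\newcommand{\myremark}{\medskip{\bf Remark }\countnow}
\newcommand{\myexample}{\medskip{\bf Example }\countnow}

\begin{document}

\title{Invariant Measures and Orbit Equivalence\\ of Aperiodic Cantor Systems}
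\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the orbit equivalence theorem of Giordano, Putnam, and Skau from minimal to arbitrary aperiodic homeomorphisms of a Cantor set. Two such systems are orbit equivalent if and only if some homeomorphism matches the values of their invariant measures, finite and infinite, on clopen sets. The same theorem holds for the tail equivalence relations of arbitrary Bratteli diagrams, and every aperiodic homeomorphism is orbit equivalent to such a relation. For stationary diagrams and aperiodic substitution systems we deduce a complete invariant of the type of a clopen values set.
\end{abstract}

\section{Introduction}

Two equivalence relations on topological spaces are {\it orbit equivalent} if a homeomorphism carries one onto the other. Giordano, Putnam, and Skau \cite{GPS95} proved that minimal homeomorphisms of a Cantor set, and tail equivalence relations of simple Bratteli diagrams, are classified up to orbit equivalence by their sets of invariant probability measures. There are now several proofs of this theorem \cite{Put,HKY,MR,Mel}, and it has been extended to free minimal $\Z^d$-actions \cite{GMPS}. All of them rely on minimality.

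Much less is known about non-minimal systems. Aperiodic homeomorphisms have Bratteli-Vershik models \cite{HPS,Med06}. Locally compact minimal systems were studied by Danilenko \cite{Dan} and Matui \cite{Mat02}, and the relation between orbit equivalence and ordered cohomology by Boyle and Handelman \cite{BH}. Under mild assumptions the orbit relation can be recovered from its full group \cite{Med11}. Bezuglyi, Kwiatkowski, Medynets, and Solomyak \cite{BKMS} found the finite and infinite ergodic measures on stationary Bratteli diagrams and drew attention to the orbit equivalence problem for aperiodic systems. They gave two uniquely ergodic aperiodic systems which have the same clopen values set and are not orbit equivalent, and they observed that infinite measures tell these systems apart. Further examples are in \cite{BK}. To our knowledge, no classification by measures has been available even for stationary diagrams.

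The goal of this paper is to show that, once infinite measures are taken into account, there is no other obstruction. For a countable Borel equivalence relation $\Rk$ on a zero-dimensional compact metrizable space, let $\Mk(\Rk)$ be the set of restrictions to the algebra of clopen sets of all $\sigma$-finite $\Rk$-invariant Borel measures. These are functions with values in $[0,\infty]$. For clopen sets $A,B$ write $A\approx_\Rk B$ if $\mu(A)=\mu(B)$ for all $\mu\in\Mk(\Rk)$.

\begin{theorem}\label{main}
For $i=1,2$, let $\Rk^i$ be an equivalence relation on a zero-dimensional compact metrizable space $X^i$ which is either the orbit relation of an aperiodic homeomorphism or the tail equivalence relation of a Bratteli diagram. The following are equivalent:

(i) $\Rk^1$ and $\Rk^2$ are orbit equivalent;

(ii) there is a homeomorphism $X^1\to X^2$ carrying $\Mk(\Rk^1)$ onto $\Mk(\Rk^2)$;

(iii) there is a homeomorphism $f:X^1\to X^2$ such that, for all clopen $A,B\subset X^1$, we have $A\approx_{\Rk^1}B$ if and only if $f(A)\approx_{\Rk^2}f(B)$.
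\end{theorem}

Nothing is assumed about the number of minimal components, about recurrence, or about the diagrams. It is essential that measures are compared on clopen sets only. As Borel measures, the counting measures of the orbits would determine the relation for a trivial reason. On clopen sets, the counting measure of a recurrent orbit records only the closure of that orbit. For a minimal relation, every invariant measure is either finite or infinite on all non-empty clopen sets, so Theorem \ref{main} contains the classification of \cite{GPS95}. We do not use that classification in the proof.

Homeomorphisms are reduced to diagrams by the following result, whose minimal case is also due to Giordano, Putnam, and Skau.

\begin{theorem}\label{affable}
The orbit relation of every aperiodic homeomorphism of a zero-dimensional compact metrizable space is orbit equivalent to the tail equivalence relation of a Bratteli diagram.
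\end{theorem}

For stationary diagrams and aperiodic substitutions we conclude that the joint values of the measures found in \cite{BKMS} form a complete invariant (Theorem \ref{values}).

We briefly describe the proof. The usual route in the minimal case goes through an absorption theorem \cite{GPS04,Mat08}, which requires room for infinitely many disjoint copies of a small closed set. This method adapts to Theorem \ref{affable}, where the closed set can be chosen to consist of recurrent points. It does not apply directly to the comparison of two diagrams, because an orbit may meet a clopen set in finitely many points, and such orbits may be dense. Instead, we reduce the problem to two diagrams with the same vertices and almost the same incidence matrices, and recode the paths explicitly. The surplus edges produce a ``carry'' which is passed from level to level, and the difficulty is to make the tail of the output independent of the carries received at the start. To achieve this we construct a finite family of recodings at each vertex. The family is indexed by a graph with edges of two colors, one color controlling the recodings and the other their inverses.

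The paper is organized as follows. Section 2 contains notation and standard facts. The two-colored graphs are constructed in Section 3 and the recoding in Section 4. In Section 5 we prove Theorem \ref{main} for diagrams, and in Section 6 we prove Theorem \ref{affable}. Section 7 contains the applications.

\section{Bratteli diagrams and local maps}

All spaces are compact, metrizable, and zero-dimensional. Isolated points are allowed. For an equivalence relation $\Rk$, we denote by $\Rk(x)$ the class of $x$ and by $\Rk(A)$ the saturation of a set $A$.

A {\it Bratteli diagram} has finite vertex sets $V_0=\{v_0\},V_1,V_2,\ldots$ and finitely many edges from $V_{n-1}$ to $V_n$ for each $n$. Every vertex is the source of an edge, and every vertex except $v_0$ is the range of an edge. The range of an edge or a finite path $e$ is denoted by $r(e)$. On the space $X$ of infinite paths from $v_0$, let $\Rk_n$ be the relation of having the same edges after level $n$; thus $\Rk_0$ is equality. The {\it tail equivalence relation} is $\Rk=\bigcup_n\Rk_n$. By an {\it AF relation} we mean an equivalence relation together with a homeomorphism identifying it with a tail equivalence relation.

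\mydefinition Let $\Rk$ be an AF relation on $X$. A {\it local map} is a continuous map from a clopen subset of $X$ to $X$ whose graph lies in some $\Rk_n$. A clopen set $D$ is a {\it complete section} if $\Rk(D)=X$. A set is {\it sparse} if it is closed and meets each class at most once.
\medskip

On each sufficiently small cylinder set, a local map replaces one initial segment by another. In particular, it is a local homeomorphism.

\begin{lemma}\label{local}
{\bf (a)} If $A,B$ are clopen and $A\subset\Rk(B)$, there is a local map $A\to B$ equal to the identity on $A\cap B$. If $Z$ is sparse, $U$ is open, and $Z\subset\Rk(U)$, then some clopen neighborhood of $Z$ admits an injective local map into $U$.

{\bf (b)} For every clopen $D$ and every $n$, there is a local retraction of $D$ onto a clopen subset whose fibers are the classes of $\Rk_n|_D$.

{\bf (c)} If there is a local bijection $A\to A'$, then every injective local map from a clopen subset of $A$ into $A'$ extends to a local bijection $A\to A'$.
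\end{lemma}

{\it Proof.} Part (a) follows from compactness, since a local homeomorphism which is injective on a compact set is injective on a neighborhood of it. For (b), order the paths of length $n$ and choose the first point of each class. For (c), write all the sets involved as unions of cylinders of one large length, and count the cylinders ending at each vertex. \qed

We will produce diagrams in the following standard way. Let $D_0=X$, let $f_n:D_{n-1}\to D_n$ be surjective local homeomorphisms, and put $\pi_n=f_n\cdots f_1$. Choose clopen partitions $V_n$ of $D_n$, with $V_0=\{X\}$. If $V_n$ is fine enough, then for $u\in V_n$ the set $f_n^{-1}(u)$ splits into clopen {\it sheets}, each mapped homeomorphically onto $u$ and contained in some $v\in V_{n-1}$. Regard such a sheet as an edge from $v$ to $u$. Paths of length $n$ then correspond to sheets of $\pi_n$. Call the partitions {\it adapted} if the diameters of the latter sheets tend to zero. This holds whenever each $V_n$ is sufficiently fine, given the previous choices. For adapted partitions, $X$ is identified with the path space, and the tail equivalence relation becomes
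\begin{equation}\label{kernel}
\{(x,y):\ \pi_n(x)=\pi_n(y)\ \mbox{for some}\ n\}.
\end{equation}

Let $U$ be clopen. An $\Rk|_U$-invariant probability measure extends uniquely to a $\sigma$-finite invariant measure concentrated on $\Rk(U)$, and the extension preserves ergodicity. The next lemma is the compactness argument of Glasner and Weiss \cite{GW}.

\begin{lemma}\label{GW}
Let $g$ be a continuous real function on $U$ such that $\int g\,d\mu>0$ for every $\Rk|_U$-invariant probability measure $\mu$. Then, for all large $n$, the sum of $g$ over every class of $\Rk_n|_U$ is positive.
\end{lemma}

{\it Proof.} Otherwise, for infinitely many $n$, take the uniform measure on a class with non-positive sum. A weak$^*$ limit point $\mu$ of these measures is invariant and satisfies $\int g\,d\mu\le0$. \qed

\section{Labels and converters}

This section is purely combinatorial. A {\it label graph} is a finite graph whose edges are colored $1$ and $2$. To avoid confusion with diagrams, we call its vertices {\it labels} and its edges {\it links}. We write $[s]$ for the generator corresponding to $s$ in the free abelian group on the labels.

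\mydefinition\label{converter} A {\it converter} from a label graph $\Lam$ to a label graph $\Lam'$ consists of two families of maps $\varphi^1_j,\varphi^2_j:\Lam\to\Lam'$, indexed by a finite set $J$, and, for each $t\in\Lam$, a partial matching $\theta_t$ between the first family and the second, such that

(i) two maps matched by $\theta_t$ have the same value at $t$;

(ii) if $\{s,t\}$ is a link of color $i$ and $\varphi^i_j(s)\ne\varphi^i_j(t)$, then $\{\varphi^i_j(s),\varphi^i_j(t)\}$ is a link of color $i$, and $\theta_s$ and $\theta_t$ match $\varphi^i_j$ with one and the same member of the other family.

The {\it size} of the converter is $|J|$, and its {\it boundary} is the function
$$
\partial(t)=\sum_{j\in J}\bigl([\varphi^1_j(t)]-[\varphi^2_j(t)]\bigr),\qquad t\in\Lam.
$$
Sizes and boundaries add under disjoint unions of converters.

\begin{proposition}\label{labels}
There are label graphs $\Lam_n$, $n\ge0$, with subsets $S_n,P_n\subset\Lam_n$, distinguished labels $\alpha\in S_n\cap P_n$ and $1\in S_n$, and weights $\eps:\Lam_n\to\{0,1,\ldots,N_n\}$, where $N_n=|S_n|$, such that:

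{\bf (a)} $\eps(1)=1$, $\eps=0$ on $P_n$, and $\sum_{s\in S_n}\eps(s)=N_n$.

{\bf (b)} For each color, any two labels in $S_n$ are joined by a chain of links of that color.

{\bf (c)} Let $m<n$, $t_0\in\Lam_m\setminus P_m$, and $s,s'\in S_n$. There is a converter from $\Lam_m$ to $\Lam_n$ whose boundary is $[s']-[s]$ at $t_0$ and zero elsewhere. Moreover, it is {\em based}, which means that for all $i,j$ the map $\varphi^1_j$ is matched with $\varphi^2_j$ by $\theta_\alpha$, the value $\varphi^i_j(\alpha)$ lies in $S_n$, and $\eps\circ\varphi^i_j$ is constant on $P_m$.
\end{proposition}

{\it Proof.} The labels will be dyadic rationals. A {\it link of generation} $l\ge0$ is an interval $[j16^{-l},(j+1)16^{-l}]$, $j\in\Z$, regarded as joining its endpoints. Its color is $1$ if $l$ is even and $2$ if $l$ is odd. Each link is divided into 16 children, and we call those in positions $5,\ldots,12$ {\it central}. Thus every link has four pairwise disjoint central children, and every central link has at least four siblings on its right. The generation of a dyadic rational $t$ is the least $l\ge 0$ with $t\in16^{-l}\Z$.

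{\it Step 1.} Fix $k$ and an interval $I=[c,c+\frac14]$ with $c\in\frac14\Z$. A {\it system} consists of two finite families $\Fk^1,\Fk^2$ of continuous functions $[0,1]\to I$ with the following structure.
\begin{itemize}
\item[(S1)] Each function has a non-empty finite set of pairwise disjoint central links, called its {\it ramps}. It maps each ramp affinely onto a link of the same color, and it is locally constant outside the ramps.
\item[(S2)] If $\varphi\in\Fk^i$, then every link of color $i$ in $[0,1]$ either lies in a ramp of $\varphi$, or has the same value of $\varphi$ at its two ends.
\item[(S3)] The ramps of generation at most $k$ occurring in $\Fk^1$ are paired bijectively with those occurring in $\Fk^2$. Paired ramps are the same interval and carry the same affine map.
\end{itemize}
The {\it reduced boundary} of a system is the function
$$
t\mapsto\sum_{\varphi\in\Fk^1}([\varphi(t)]-[\varphi(0)])-\sum_{\varphi\in\Fk^2}([\varphi(t)]-[\varphi(0)]),\qquad t\in16^{-k}\Z\cap(0,1].
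$$
We claim that it can be prescribed arbitrarily, as long as each value is an integer combination of dyadic points of $I$ with coefficient sum zero.

Let $t_0\in(0,1]$ have generation $j\le k$, and let $i$ be the color of generation $j+1$. Let $a,b$ be the ends, in either order, of a link of color $i$ in $I$. Put into $\Fk^i$ a function which passes from $a$ to $b$ on a central child of $[t_0-16^{-j},t_0]$ and, if $t_0<1$, returns to $a$ on a central child of $[t_0,t_0+16^{-j}]$. It equals $a$ at all points of generation at most $j$ except $t_0$. Links of color $i$ have generation at least $j+1$ or at most $j-1$, so (S2) holds.

We now arrange (S3). At each stage, every unpaired ramp belongs to the family whose index is its color. Let $g$ be an unpaired ramp of generation $l\le k$, with image $g'$. Add to the other family a function which first has the ramp $g\to g'$, and then runs back through the 16 children of $g'$. For the way back, use 16 pairwise disjoint central links of generation $l+1$ lying in the four siblings immediately to the right of $g$. Pair the two copies of $g$. The new function takes a single value outside the interior of the parent of $g$, and hence at all points of generation at most $l-1$. The links relevant to (S2) for this function have generation at least $l+1$ or at most $l-1$, so (S2) holds. The new unpaired ramps have generation $l+1$ and belong to the family of their color. Therefore the process terminates.

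Since $l-1\ge j$ throughout, the added functions do not affect the reduced boundary at points of generation at most $j$. On these points it equals $\pm([b]-[a])$ at $t_0$ and vanishes elsewhere. Any two dyadic points of $I$ are joined within $I$ by a chain of links of color $i$. By taking unions of systems, we can therefore prescribe the values at the points of generation $j$ without changing those at lower generations. Doing this for $j=0,1,\ldots,k$ proves the claim.

{\it Step 2.} Put $k_0=2$. Given $k_m$, apply Step 1 with $k=k_m$. For each $t_0\in16^{-k_m}\Z\cap(0,1]$, each $c\in\{0,\frac14,\frac12,\frac34\}$, and each sign, fix a system with reduced boundary $\pm([c+\frac14]-[c])$ at $t_0$ and zero elsewhere. Adding integer constants to the functions gives such systems for all $c\in\frac14\Z$. Let $l_m\ge2$ be an even upper bound for the generations of the images of all their ramps. Put $k_{m+1}=k_m+l_m$ and $L_m=16^{l_m}$, and define
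$$
\Lam_m=16^{-k_m}\Z\cap[-L_m,1],\quad S_m=\tfrac14\Z\cap[-L_m,1],\quad P_m=\Lam_m\cap[-L_m,0].
$$
The links of $\Lam_m$ are those of generation at most $k_m$. Let $\alpha=-L_m$. Let $\eps(1)=1$, $\eps(\frac12)=N_m-1$, and $\eps=0$ elsewhere. Then (a) holds, and links of generations $2$ and $1$ give (b).

It suffices to prove (c) when $s,s'$ are the ends of an interval $I=[c,c+\frac14]$. Take the corresponding system and extend each of its functions $\varphi$ to $[-L_m,0]$ as follows. If $\varphi(0)$ is an end of $I$, extend it as a constant. Otherwise start, at $-L_m$, from the end of $I$ which is an odd multiple of $\frac14$. Move towards $\varphi(0)\in16^{-l_m}\Z$ at speed $16^{-l_m}$, and stay there on arrival. Each unit interval in $[-L_m,0]$ is then mapped to a point or affinely onto a link of the same color, and $\eps\circ\varphi$ is constant on $P_m$.

For each $\varphi$, add to the other family a {\it companion} function, equal to $\varphi$ on $[-L_m,0]$ and constant on $[0,1]$. Let $J$ index the pairs formed by a function and its companion. For $t\le0$, let $\theta_t$ match each function with its companion. For $t>0$, match two functions when they have paired ramps containing $t$. This is a partial matching because the ramps of a function are disjoint.

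All these functions map $\Lam_m$ into $\Lam_n$, since $k_n\ge k_m+l_m$. Condition (i) of Definition \ref{converter} is clear. Condition (ii) is clear for links in $[-L_m,0]$, and for links in $[0,1]$ it follows from (S1)--(S3). The boundary is the reduced boundary of the system, extended by zero to $P_m$. \qed

We fix these graphs for the rest of the paper. In the free abelian group on $\Lam_n$, put
$$
\zeta=\sum_{s\in S_n}([s]-[1]).
$$
If $\eps$ is extended linearly, then $\eps(\zeta)=0$. By (c), for each $n\ge1$ there is a positive integer $G_n$ with the following property. Let $m<n$, and let $c,b:\Lam_m\to\Z$ vanish on $P_m$ and be bounded in absolute value by an integer $p$. Then there is a based converter from $\Lam_m$ to $\Lam_n$ with
\begin{equation}\label{conv}
|J|\le G_np,\qquad \partial(t)=c(t)([\alpha]-[1])-b(t)\zeta.
\end{equation}
Put $H_n=2G_n+1$ and $K_n=2nH_nN_n$. These constants do not depend on any diagram.

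\section{Orbit equivalence of close diagrams}

Let $B^1,B^2$ be Bratteli diagrams with the same vertex sets $V_n$. For $v\in V_n$, let $a^i_v\in\Z^{V_{n+1}}$ be the vector whose entry $a^i_v(u)$ is the number of edges from $v$ to $u$ in $B^i$. Put
$$
a_v=\min(a^1_v,a^2_v),\qquad d_v=a^1_v-a^2_v .
$$
Minima, absolute values, and inequalities of vectors are taken entrywise.

\mydefinition The diagrams are {\it close} if there are sets $C_v\subset\Z^{V_{n+1}}$, for $n\ge 0$ and $v\in V_n$, such that
\begin{itemize}
\item[(C1)] $K_{n+1}K_{n+2}\,|c|\le a_v$ for all $c\in C_v$;
\item[(C2)] $jd_v\in C_v$ for $j=0,1,\ldots,N_n$;
\item[(C3)] if $c\in C_v$, $k\in\Z^{V_{n+1}}$, and $|k|\le a_v$, then there are $c^u\in C_u$ with
$$
\sum_{u\in V_{n+1}}\bigl(c(u)a^1_u+k(u)d_u\bigr)=\sum_{u:\,a_v(u)>0}c^u .
$$
\end{itemize}

\begin{theorem}\label{close}
The tail equivalence relations of close diagrams are orbit equivalent.
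\end{theorem}

The proof occupies the rest of the section. We construct a homeomorphism $h_{v,t}$ for every $v\in V_m$ and $t\in\Lam_m$. The map $h_{v,1}$ will recode all paths starting at $v$. The map $h_{v,\alpha}$ will be assembled directly from the maps of the next level, and the other labels will interpolate between these two.

\subsection{Blocks and rows}

Identify $a_v(u)$ of the edges from $v$ to $u$ in $B^1$ with as many edges in $B^2$. Call these edges {\it common} and the others {\it extra}. The extra edges with source $v$ are counted by the positive part $d_v^+$ in $B^1$ and by the negative part $d_v^-$ in $B^2$.

For $v\in V_n$, let $\wh X^i_v$ be the space of infinite paths of $B^i$ starting at $v$, with one modification: each extra edge with source $v$ is replaced by $N_n$ numbered copies. For $t\in\Lam_n$, let $X^i_{v,t}\subset\wh X^i_v$ consist of the paths whose first edge is common or is one of the first $\eps(t)$ copies of an extra edge. Thus $X^i_{v,1}$ is the ordinary path space. The set $X^i_{v,\alpha}$, which we call the {\it core}, is contained in every $X^i_{v,t}$. Two paths of $B^i$ are tail equivalent if they eventually agree, even if they start at different vertices.

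Let $v\in V_m$ and $u\in V_n$, with $m<n$, and let $s\in\Lam_n$. A {\it block} of {\it type} $(u,s)$ and {\it level} $n$ on {\it side} $i$ is an injective map $\beta:X^i_{u,s}\to\wh X^i_v$ of the form
\begin{equation}\label{block}
\beta(x)=\ov p\,x\ \mbox{ on the core},\qquad \beta(ey)=\ov p_e\,y\ \mbox{ for each copy $e$ of an extra edge},
\end{equation}
where $\ov p,\ov p_e$ are finite paths. A block preserves tail classes and is a homeomorphism onto a clopen set, with which we identify it when speaking of partitions. A {\it row} is a pair $(\beta^1,\beta^2)$ of blocks of the same type, one on each side. Rows can be prefixed by finite paths of common edges.

For $w\in V_{n-1}$ and $u\in V_n$ put $p_w(u)=\lfloor a_w(u)/K_n\rfloor$. For each $m=0,\ldots,n-1$, choose $H_np_w(u)$ sets of $N_n$ common edges from $w$ to $u$, called {\it kits of index} $m$. All kits are chosen disjoint. They use $K_np_w(u)/2\le a_w(u)/2$ edges in total. Let $q_w(u)$ be the total number of kits from $w$ to $u$. The remaining common edges are called {\it plain}, and so are paths made of them. The empty path counts as plain.

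Enumerate the edges of a kit as $e_s$, $s\in S_n$. On each side, the paths starting with an edge of the kit can be partitioned into blocks of types $(u,s)$, one for each $s\in S_n$. Indeed, define the block of type $(u,s)$ on the core by $x\mapsto e_sx$. For each extra edge $e$ with source $u$, there remain the $N_n$ cylinders of the paths $e_se$, and we give $\eps(s)$ of them to the block of type $(u,s)$. This is possible by Proposition \ref{labels}(a). Thus each kit yields one row of each type $(u,s)$, $s\in S_n$.

A plain edge $e$ yields a row of type $(r(e),1)$, both of whose blocks are $x\mapsto ex$. The rows of all kits and plain edges with source $w$ partition the two cores at $w$. We call this finite family the {\it expansion} of $w$. To {\it expand} a block $\beta$ of type $(w,\alpha)$ is to replace it by the blocks $\beta\beta'$, where $\beta'$ runs over the blocks of the expansion of $w$ on the same side. Counted by vertex and label, the resulting blocks are
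\begin{equation}\label{expansion}
a_w[1]+q_w\zeta .
\end{equation}

\subsection{Rearranging the kits}

Fix $v\in V_m$. For a finite plain path $\sigma$ from $v$, let $\Omega^i_\sigma$ be the set of paths of $B^i$ in which $\sigma$ is followed by an edge from a kit of index $m$. It is partitioned by the rows of these kits, prefixed by $\sigma$. The sets $\Omega^i_\sigma$ are pairwise disjoint. The complement of the core in $X^i_{v,t}$ is partitioned into the {\it extra blocks} $y\mapsto ey$, of type $(r(e),1)$.

For each $t\in\Lam_m$ we will construct a family $\Uk_{v,t}$ of rows which partitions, on each side, the union of the extra blocks and all the sets $\Omega^i_\sigma$. The {\it balance} of a finite collection of blocks is the number of blocks on side $1$ minus the number on side $2$, counted by vertex and label. The extra blocks have balance $\eps(t)d_v[1]$.

By induction on the length of $\sigma$, we define {\it carries} $c_\sigma(t),b_\sigma(t)\in\Z^{V_n}$, where $w=r(\sigma)\in V_{n-1}$. They will vanish for $t\in P_m$ and satisfy
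\begin{equation}\label{carry}
c_\sigma(t)\in C_w,\qquad |b_\sigma(t)|\le p_w.
\end{equation}
For the empty path put $c_\emptyset(t)=\eps(t)d_v$ and $b_\emptyset(t)=0$; here we use (C2).

Suppose the carries at $\sigma$ are defined. Fix $u\in V_n$, and write $c(t),b(t)$ for their entries at $u$. By (C1) and (\ref{carry}), both are bounded in absolute value by $p=p_w(u)$. Choose a based converter as in (\ref{conv}). There are $H_np$ kits of index $m$ from $w$ to $u$, so in $\Omega_\sigma$ we can choose the following distinct rows, independently of $t$:
\begin{itemize}
\item for each $j\in J$, a {\it main} row $(\beta^1_j,\beta^2_j)$ of type $(u,\varphi^1_j(\alpha))=(u,\varphi^2_j(\alpha))$;
\item for each $j\in J$, a {\it padding} row of type $(u,\alpha)$;
\item $p$ {\it spare} rows of type $(u,\alpha)$.
\end{itemize}
Expand both blocks of every padding row. By (C1) and (C2), the number of plain edges from $u$ to any $u'\in V_{n+1}$ is at least $a_u(u')/2\ge N_n|d_u(u')|$. We can therefore extend $\beta^i_j$ to an injective map $\wh\beta^i_j$ of the form (\ref{block}) on all of $\wh X^i_u$. To do so, send the cylinder of each missing copy of an extra edge onto a block which comes from a plain edge in the expansion of the $j$-th padding row.

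Given $t$, we make two further changes. First, we cut the image of $\wh\beta^i_j$ into the block
\begin{equation}\label{variable}
\wh\beta^i_j\big|_{X^i_{u,s}},\qquad s=\varphi^i_j(t),
\end{equation}
and the blocks $y\mapsto\wh\beta^i_j(ey)$, of label $1$, for the remaining copies $e$ of extra edges. Second, we expand $|c(t)|$ spare blocks, on side $1$ if $c(t)>0$ and on side $2$ if $c(t)<0$. Having done this for every $u$, we have partitioned $\Omega^1_\sigma$ and $\Omega^2_\sigma$ into blocks of levels $n$ and $n+1$.

At the vertex $u$ the blocks of level $n$ have balance $\partial(t)-c(t)[\alpha]$. So their total balance is
\begin{equation}\label{balance1}
-c_\sigma(t)[1]-b_\sigma(t)\zeta .
\end{equation}
To find the balance at level $n+1$, put
$$
k^i(u)=\sum_{j\in J}\bigl(\eps(\varphi^i_j(t))-\eps(\varphi^i_j(\alpha))\bigr).
$$
Then $k^1(u)-k^2(u)=\eps(\partial(t))=-c(t)$ and $|k^2(u)|\le N_nG_np\le a_w(u)$. Also $k^2(u)=0$ for $t\in P_m$, since the converter is based. The expanded padding rows had balance zero, and the first change adds
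$$
-k^1(u)d_u^++k^2(u)d_u^-=c(t)d_u^+-k^2(u)d_u
$$
blocks of label $1$. The second change adds $c(t)(a_u[1]+q_u\zeta)$, by (\ref{expansion}). Since $a_u+d_u^+=a^1_u$, the balance at level $n+1$ is
\begin{equation}\label{balance2}
\sum_{u\in V_n}\bigl(c_\sigma(t)(u)\,a^1_u-k^2(u)d_u\bigr)[1]\ +\ \sum_{u\in V_n}c_\sigma(t)(u)\,q_u\,\zeta .
\end{equation}

We distribute this balance among the plain extensions $\sigma e$. Write the first sum as $\sum c^u$ according to (C3), taking all $c^u=0$ if $t\in P_m$. For each $u$ with $a_w(u)>0$, put $c_{\sigma e}(t)=c^u$ for one plain edge $e$ from $w$ to $u$, and $c_{\sigma e}(t)=0$ for the others. By (C1),
$$
|c_\sigma(t)(u)|\,q_u\le\tfrac12K_{n+1}|c_\sigma(t)(u)|\,p_u\le\tfrac12a_w(u)\,p_u .
$$
There are at least $a_w(u)/2$ plain edges $e$ from $w$ to $u$. Hence $c_\sigma(t)(u)q_u$ is a sum, over these edges, of integer vectors $b_{\sigma e}(t)$ with $|b_{\sigma e}(t)|\le p_u$. Again we take them to be zero if $t\in P_m$. This completes the induction.

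It remains to pair the blocks into rows. By (\ref{balance1}), the extra blocks together with the blocks of level $m+1$ in $\Omega_\emptyset$ have balance zero. By (\ref{balance1}) and (\ref{balance2}), for each $\sigma$ ending at level $n-1$, the blocks of level $n+1$ in $\Omega_\sigma$ and in all the sets $\Omega_{\sigma e}$ have total balance zero. Every block belongs to exactly one of these finite groups. Within each group, first pair the blocks (\ref{variable}) as prescribed by the matchings $\theta_t$ of the converters; their types agree by Definition \ref{converter}(i). Then pair the remaining blocks in any way which respects types.

This defines $\Uk_{v,t}$ for $t\ne\alpha$. For $t=\alpha$ there are no extra blocks, and we let $\Uk_{v,\alpha}$ consist of the original kit rows in the sets $\Omega_\sigma$, with nothing expanded. Since the converters are based, in this case too the blocks (\ref{variable}) are paired as prescribed by $\theta_\alpha$.

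\subsection{The homeomorphisms}

For $v\in V_m$ and $t\in\Lam_m$, let $\Tk_{v,t}$ consist of the following rows:
\begin{itemize}
\item the rows of $\Uk_{v,t}$;
\item for each non-empty plain path $\sigma$ from $v$, the rows of $\Uk_{r(\sigma),1}$ prefixed by $\sigma$;
\item for each plain path $\sigma$ from $v$, the rows of the kits of index less than $m$ with source $r(\sigma)$, prefixed by $\sigma$.
\end{itemize}
Let $Z_v$ be the closed set of infinite plain paths from $v$. On side $i$, the rows of $\Tk_{v,t}$ partition $X^i_{v,t}\setminus Z_v$. Indeed, consider the first non-plain edge $e$ of a path. If $e$ is extra, the path is covered by the family $\Uk$ attached to the source of $e$. If $e$ lies in a kit of index $m'\ge m$, it is covered by the family attached to its vertex of level $m'$. Otherwise it is covered by a row of the third kind.

There are finitely many rows of each level in $\Tk_{v,t}$. For $n\ge m+2$, the two blocks of a row of level $n$ lie in the cylinder of one plain path ending at level $n-2$.

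\begin{lemma}\label{homeo}
There are homeomorphisms $h_{v,t}:X^1_{v,t}\to X^2_{v,t}$, equal to the identity on $Z_v$, such that
\begin{equation}\label{row}
h_{v,t}\circ\beta^1=\beta^2\circ h_{u,s}
\end{equation}
for every row $(\beta^1,\beta^2)\in\Tk_{v,t}$ of type $(u,s)$. For $t=\alpha$, this equation also holds for all rows of the expansion of $v$.
\end{lemma}

{\it Proof.} We start with an observation. Let $\beta_1,\beta_2,\ldots$ be a sequence of blocks from the families $\Tk$, or of maps $\wh\beta^i_j$, each with values in the domain of the preceding one. Then
\begin{equation}\label{shrink}
\mbox{the images of $\beta_1\cdots\beta_k$ decrease to a single point as $k\to\infty$.}
\end{equation}
Indeed, the image of $\beta_k$ lies in a core or in the cylinder of a single edge. By (\ref{block}), the image of $\beta_{k-1}\beta_k$, and hence that of $\beta_1\cdots\beta_k$, lies in the cylinder of a path reaching the level of $\beta_{k-1}$. These levels strictly increase.

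Let $x\in X^1_{v,t}$. If $x\notin Z_v$, there is a unique row $(\beta^1_1,\beta^2_1)$ of $\Tk_{v,t}$, of type $(u,s)$ say, with $x=\beta^1_1(x_1)$. Repeat this with $x_1$ and $\Tk_{u,s}$, and so on. If some $x_k$ is an infinite plain path, put $h_{v,t}(x)=\beta^2_1\cdots\beta^2_k(x_k)$. Otherwise let $h_{v,t}(x)$ be the point determined by $\beta^2_1,\beta^2_2,\ldots$ in (\ref{shrink}). Then (\ref{row}) holds, and the same procedure with the sides exchanged gives the inverse map.

The map $h_{v,t}$ is continuous at the points of $Z_v$, by the two properties stated just before the lemma. By (\ref{row}), it is continuous at all points for which the procedure stops. At the other points continuity follows from (\ref{shrink}), because the images of $\beta^1_1\cdots\beta^1_k$ are open. So $h_{v,t}$ is a homeomorphism.

Finally, $\Tk_{v,\alpha}$ contains the rows of all kits with source $v$. For a plain edge $e$ from $v$ to $u$, the rows of $\Tk_{v,\alpha}$ in the cylinder of $e$ are exactly the rows of $\Tk_{u,1}$ prefixed by $e$. Hence $h_{v,\alpha}(ex)=e\,h_{u,1}(x)$. \qed

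Let $\ov h_{v,t}(x)$ denote the tail class of $h_{v,t}(x)$. Applying (\ref{row}) to the extra blocks gives
\begin{equation}\label{extra}
\ov h_{v,t}(ey)=\ov h_{r(e),1}(y)\quad\mbox{if $e$ is a copy of an extra edge.}
\end{equation}
We use this formula to extend $\ov h_{v,t}$ to all of $\wh X^1_v$. The next lemma is the reason for introducing converters.

\begin{lemma}\label{link}
If $v\in V_m$ and $\{s,t\}$ is a link of color $1$ in $\Lam_m$, then $\ov h_{v,s}=\ov h_{v,t}$.
\end{lemma}

{\it Proof.} Consider the maps $\wh\beta^1_j$ used in the construction of the families $\Uk_{v,t}$, for all $\sigma$ and $u$. For every label $t\in\Lam_m$ we have
\begin{equation}\label{classes}
\ov h_{v,t}\circ\wh\beta^1_j=\ov h_{u,\varphi^1_j(t)}\quad\mbox{on }\wh X^1_u .
\end{equation}
This follows from (\ref{row}) and (\ref{extra}); for $t=\alpha$ we also apply the last statement of Lemma \ref{homeo} to the padding block.

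Outside the images of the maps $\wh\beta^1_j$, the function $\ov h_{v,t}$ does not depend on $t$. This is clear outside the sets $\Omega^1_\sigma$. Any other such point has the form $\beta(y)$, where $\beta$ is a kit block, of type $(u,s_0)$ say. The value of $\ov h_{v,t}$ at this point is $\ov h_{u,s_0}(y)$ whether or not $\beta$ was expanded, again by the last statement of Lemma \ref{homeo}.

Suppose now that $\ov h_{v,s}(x)\ne\ov h_{v,t}(x)$. Then $x=\wh\beta^1_j(x_1)$ for one of the above maps. Put $s_1=\varphi^1_j(s)$ and $t_1=\varphi^1_j(t)$. By (\ref{classes}), $\ov h_{u,s_1}(x_1)\ne\ov h_{u,t_1}(x_1)$. Hence $s_1\ne t_1$, and $x_1$ lies in the core by (\ref{extra}). By Definition \ref{converter}(ii), $\{s_1,t_1\}$ is a link of color $1$, and $\theta_s$ and $\theta_t$ match $\varphi^1_j$ with the same $\varphi^2_{j'}$. Therefore
$$
h_{v,s}(x)=\wh\beta^2_{j'}\bigl(h_{u,s_1}(x_1)\bigr),\qquad h_{v,t}(x)=\wh\beta^2_{j'}\bigl(h_{u,t_1}(x_1)\bigr).
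$$
The argument now applies to $u,s_1,t_1,x_1$, and can be repeated indefinitely. By (\ref{shrink}) we get $h_{v,s}(x)=h_{v,t}(x)$, a contradiction. \qed

{\it Proof of Theorem \ref{close}.} By Lemma \ref{link} and Proposition \ref{labels}(b), for $v\in V_m$ all the functions $\ov h_{v,s}$ with $s\in S_m$ coincide. Denote this function by $\ov h_v$. We claim that
\begin{equation}\label{edge}
\ov h_v(ey)=\ov h_u(y)
\end{equation}
for every edge $e$ of $B^1$ from $v$ to $u$ and every $y\in X^1_{u,1}$. For an extra edge this is (\ref{extra}). For a plain edge it follows from $h_{v,\alpha}(ey)=e\,h_{u,1}(y)$. If $e$ lies in a kit, then $ey=\beta(y')$ for a kit block $\beta$ of some type $(u,s)$, $s\in S_{m+1}$. Here either $y'=y$, or $y$ and $y'$ differ only in which copy of an extra edge they start with. So
$$
\ov h_v(ey)=\ov h_{v,\alpha}(\beta(y'))=\ov h_{u,s}(y')=\ov h_u(y).
$$

By (\ref{edge}), the homeomorphism $h_{v_0,1}$ sends tail equivalent paths to tail equivalent paths. The proofs of Lemma \ref{link} and (\ref{edge}) apply equally to the inverse maps, with the sides exchanged and color $2$ in place of color $1$. Thus $h_{v_0,1}$ is an orbit equivalence. \qed

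\section{Classification of tail equivalence relations}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) in Theorem \ref{main} are immediate. In this section we prove (iii)$\Rightarrow$(i) for AF relations. We may assume that $\Rk^1$ and $\Rk^2$ are defined on the same space $X$ and that $\approx_{\Rk^1}$ and $\approx_{\Rk^2}$ coincide.

If $\gamma:A\to X$ is an injective local map of one relation, then $\mu(A)=\mu(\gamma A)$ for every $\sigma$-finite measure $\mu$ invariant under the other. Applying this to the counting measures of classes, we see that $\Rk^1(Q)=\Rk^2(Q)$ for every clopen $Q$. Denote this open set by $[Q]$. In particular, the two relations have the same complete sections.

For a local map $f$ of either relation and a continuous integer function $g$ supported in its domain, put $f_*g(y)=\sum_{f(x)=y}g(x)$. Let $\Nk(Q)$ be the subgroup of $C(X,\Z)$ generated by the functions $1_A-1_{\gamma A}$, where $A\subset[Q]$ is clopen and $\gamma$ is an injective local map of either relation.

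\begin{lemma}\label{inf}
{\bf (a)} If $g$ is supported in $[Q]$, then $g-f_*g\in\Nk(Q)$. In particular, $g\in\Nk(Q)$ implies $f_*g\in\Nk(Q)$.

{\bf (b)} If $Q\subset[Q_1]\cup\cdots\cup[Q_k]$, then $\Nk(Q)\subset\Nk(Q_1)+\cdots+\Nk(Q_k)$.

{\bf (c)} Let $g\in\Nk(Q)$, $K>0$, and $i\in\{1,2\}$. For all large $l$, every class $F$ of $\Rk^i_l$ satisfies $K\,|\sum_{x\in F}g(x)|\le|F\cap Q|$.
\end{lemma}

{\it Proof.} For (a), split the support of $g$ into clopen sets on which $g$ is constant and $f$ is injective. For (b), split each clopen $A\subset[Q]$ into clopen pieces contained in the sets $[Q_j]$. For (c), write $g$ in terms of generators, and let $U$ be the union of $Q$ and all the sets $A,\gamma A$ which occur. Every $\Rk^i|_U$-invariant probability measure $\mu$ satisfies $\int g\,d\mu=0$ by our assumption, and $\mu(Q)>0$ because $U\subset[Q]$. Now apply Lemma \ref{GW} to $1_Q\pm Kg$. \qed

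\begin{theorem}\label{AF}
Under the above assumptions, $\Rk^1$ and $\Rk^2$ are orbit equivalent.
\end{theorem}

{\it Proof.} We interlace the two relations. We construct complete sections $X=D_0=D_1\supset D_2\supset\cdots$, clopen partitions $V_n$ of $D_n$, and retractions
$$
f_{n+1},\ \rho_n:\ D_n\to D_{n+1},
$$
such that $f_n$ and $\rho_n$ are local maps of $\Rk^i$ for $i\equiv n\pmod 2$. We start with $f_1={\rm id}$ and $V_0=V_1=\{X\}$.

For each parity of $n$, there are then two sequences of maps $D_n\to D_{n+2}$, namely $f_{n+2}\rho_n$ and $f_{n+2}f_{n+1}$. The partitions will be adapted to both. The two sequences then define diagrams $B^1,B^2$ with the same vertices, in which $V_n$ is the level number $\lfloor n/2\rfloor$. We identify vectors in $\Z^{V_n}$ with functions on $D_n$ which are constant on atoms. Then, for $v\in V_n$,
$$
a^1_v=(f_{n+2}\rho_n)_*1_v,\qquad a^2_v=(f_{n+2}f_{n+1})_*1_v .
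$$
We will also construct finite sets $C_v\subset\Z^{V_{n+2}}\cap\Nk(v)$ which make the diagrams close, and we will ensure that $a_v\ge a^1_v/2$.

Suppose that $D_k,V_k,f_k$ are given for $k\le n+1$, and that $\rho_k$ and the sets $C_w$, $w\in V_k$, are given for $k<n$. Let $i\equiv n \pmod 2$. Choose an $\Rk^i$-local retraction $\rho_n:D_n\to D_{n+1}$ by Lemma \ref{local}(a). For $v\in V_n$ put
$$
\delta_v=(\rho_n)_*1_v-(f_{n+1})_*1_v\in\Nk(v).
$$
If $n\ge2$ and $w\in V_{n-2}$, then $w$ is covered by the sets $[v]$ with $a_w(v)>0$. By Lemma \ref{inf}(b), for each $c\in C_w$ we can fix a decomposition
$$
c=\sum_{v:\,a_w(v)>0}g_{w,c,v},\qquad g_{w,c,v}\in\Nk(v).
$$
After applying a local retraction $X\to D_n$, we may assume that all the summands are supported in $D_n$. Let $\Gamma_v\subset\Nk(v)$ be the finite set of all functions
$$
(\rho_n)_*g+k\delta_v,\qquad k\in\Z,\quad |k|\le N_{\lfloor n/2\rfloor}+\max_{w\in V_{n-2}}a_w(v),
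$$
where $g$ is zero or one of the $g_{w,c,v}$. For $n<2$, take $g=0$ and omit the maximum.

Put $K=K_{\lfloor n/2\rfloor+1}K_{\lfloor n/2\rfloor+2}$. Choose $l\ge n$ so large that $\Rk^i_l$ contains the graph of the $\Rk^i$-local map
$$
\rho_n\circ(f_n\rho_{n-2})\circ(f_{n-2}\rho_{n-4})\circ\cdots:\ X\to D_{n+1},
$$
and so large that the inequality of Lemma \ref{inf}(c) holds, with the constant $2K$ and $Q=\rho_n(v)$, for all $v\in V_n$ and $g\in\Gamma_v$. Let $f_{n+2}:D_{n+1}\to D_{n+2}$ be a local retraction whose fibers are the classes of $\Rk^i_l|_{D_{n+1}}$. Choose $V_{n+2}$ fine enough to be adapted to both sequences, and so that all the functions in
$$
C_v:=(f_{n+2})_*\Gamma_v,\qquad v\in V_n,
$$
are constant on its atoms.

We have $d_v=(f_{n+2})_*\delta_v$, which gives (C2). The choice of $l$ gives $2K|c|\le a^1_v$ for $c\in C_v$. In particular $|d_v|\le a^1_v/2$, so $a_v\ge a^1_v/2$, and (C1) follows. Finally, for $w\in V_{n-2}$, $c\in C_w$, and $|k|\le a_w$,
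$$
\sum_{v\in V_n}\bigl(c(v)a^1_v+k(v)d_v\bigr)=\sum_{v:\,a_w(v)>0}(f_{n+2})_*\bigl((\rho_n)_*g_{w,c,v}+k(v)\delta_v\bigr),
$$
which is (C3) for $w$. This completes the construction.

Consider the parity $n\equiv i$. By the choice of $l$, the fibers of the composition $X\to D_{n+2}$ of the first sequence are the classes of $\Rk^i_l$. By (\ref{kernel}), the tail equivalence relation of $B^1$ is $\Rk^i$. The tail equivalence relation of $B^2$ is
$$
\{(x,y):\ f_n\cdots f_1(x)=f_n\cdots f_1(y)\ \mbox{for some}\ n\},
$$
which does not depend on $i$. By Theorem \ref{close}, both $\Rk^1$ and $\Rk^2$ are orbit equivalent to it. \qed

\section{Aperiodic homeomorphisms}

Here we prove Theorem \ref{affable}. Together with Theorem \ref{AF}, it completes the proof of Theorem \ref{main}. The plan is the one used for minimal systems in \cite{GPS04,Mat08,MR,Mel}: one makes infinitely many identical cuts in the orbits, so that one more cut makes no difference. The additional point is that the cuts can be made at recurrent points only.

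The first lemma is a relative form of Krieger's theorem \cite{Kri}, modeled on \cite[Lemma 4.15]{GPS04} and \cite[Theorem 3.11]{MR}. A condition on orbit closures replaces minimality.

\begin{lemma}\label{krieger}
Let $\Sk$ be an AF relation on $X$, and let $\psi:Z\to Z'$ be a homeomorphism between sparse sets such that $\ov{\Sk(\psi z)}=\ov{\Sk(z)}$ for all $z\in Z$. Then $\psi$ extends to a homeomorphism of $X$ carrying $\Sk$ onto itself.
\end{lemma}

{\it Proof.} Starting from $D_0=D_0'=X$, we construct local retractions $f_n:D_{n-1}\to D_n$ and $f'_n:D'_{n-1}\to D'_n$, with compositions $\pi_n$ and $\pi'_n$. We also construct clopen partitions $V_n$ of $D_n$ and local bijections $\gamma_n:D_n\to D'_n$ such that
$$
z\in Z,\ \ \pi_n(z)\in v\in V_n\quad\Longrightarrow\quad\pi'_n(\psi z)\in\gamma_n(v).
$$
At the start, $V_0=\{X\}$ and $\gamma_0={\rm id}$.

For even $n$, choose $f_{n+1}$ so that the fibers of $\pi_{n+1}$ are the classes of some $\Sk_l$ with $l\ge n$. Choose $V_{n+1}$ so that the sheets of $\pi_{n+1}$ have diameter less than $1/(n+1)$. For a sheet $Q\subset v\in V_n$ of $f_{n+1}$, put
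$$
Z_Q=\{\pi'_n(\psi z):\ z\in Z,\ \pi_n(z)\in Q\}\subset\gamma_n(v).
$$
These sets are sparse and pairwise disjoint. By the assumption on orbit closures, $Z_Q\subset\Sk(Q)$. By Lemma \ref{local}(a), there are disjoint clopen neighborhoods of the sets $Z_Q$ in $\gamma_n(v)$ which admit injective local maps into the respective sheets $Q$. By Lemma \ref{local}(c), we obtain a local bijection $\gamma:D_n\to D'_n$ with $\gamma(v)=\gamma_n(v)$ for all $v$ and $Z_Q\subset\gamma(Q)$ for all $Q$. Put $f'_{n+1}=\gamma f_{n+1}\gamma^{-1}$, with sheets $\gamma(Q)$, and $\gamma_{n+1}=\gamma|_{D_{n+1}}$. For odd $n$, exchange the roles of the two sequences.

The two sequences define the same Bratteli diagram. Each of them identifies $X$ with its path space and $\Sk$ with tail equivalence. The path of $z\in Z$ under the first identification is the path of $\psi z$ under the second. Composing one identification with the inverse of the other gives the extension. \qed

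\begin{lemma}\label{split}
Let $\Ek$ be an AF relation on $X$. Let $Z$ be a closed set which is a countable union of sparse sets and whose clopen neighborhoods are all complete sections. Suppose that for each $z\in Z$ the set $Z\cap\Ek(z)$ is compact and $\Ek(z)$ has no isolated points. Then there is an AF relation $\Sk\subset\Ek$ such that

(i) $Z$ is sparse for $\Sk$;

(ii) $\Ek$ is generated by $\Sk$ and $\Ek|_Z$;

(iii) $\ov{\Sk(z)}=\ov{\Ek(z)}$ for all $z\in Z$.
\end{lemma}

{\it Proof.} Enumerate as $(A_n,W_n)$, $n\ge0$, all pairs in which $A_n$ is clopen, $W_n$ is relatively clopen in one of the given sparse sets, and $W_n\subset\Ek(A_n)$. We construct clopen sets $D_n$ decreasing from $X$ to $Z$ and local retractions $f_n:D_{n-1}\to D_n$. The relation $\Sk$ is then defined by (\ref{kernel}), and (i) is automatic.

Given $\pi_n$, choose $l_n$, larger than its predecessors, so that $\Ek_{l_n}$ contains the graph of $\pi_n$. For $z\in Z$, the set $\Ek_{l_n}(Z)\cap\Ek(z)$ is countable and compact, so each of its non-empty subsets has an isolated point. It therefore contains no non-empty relatively open subset of $\Ek(z)$. Hence the open set $U=\pi_n(A_n)\setminus\Ek_{l_n}(Z)$ meets the class of every point of $W_n$.

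By Lemma \ref{local}(a), there is an injective local map $\tau:N\to U$ on a clopen neighborhood $N$ of $W_n$. Choose a clopen set $D_{n+1}$ with $Z\subset D_{n+1}\subset D_n$, lying within distance $1/(n+1)$ of $Z$, such that $\Ek_{l_n}(D_{n+1})$ misses $\tau(N)$. Shrink $N$ so that $N\subset D_{n+1}$ and $\tau(N)$ meets each class of $\Ek_{l_n}$ at most once.

Order the paths of length $l_n$, and thereby the points of each class of $\Ek_{l_n}$. If $x\in D_n\cap\Ek_{l_n}(D_{n+1})$, take the least $l$ such that $\Ek_l(x)$ meets $D_{n+1}$, and let $f_{n+1}(x)$ be the first point of the intersection. On the rest of $D_n$, let $f_{n+1}$ be any local map into $D_{n+1}$ which is constant on the classes of $\Ek_{l_n}$ and equals $\tau^{-1}$ on $\tau(N)$. Then every point of $W_n$ is $\Sk$-equivalent to a point of $A_n$. This gives (iii).

To prove (ii), let $(x,y)\in\Ek_{l_m}$ and $F=\Ek_{l_m}(x)$. Then $\pi_m(x),\pi_m(y)\in F$. For $n\ge m$, the map $f_{n+1}$ sends $F\cap D_n$ into $F$ if $F$ meets $D_{n+1}$, and is constant on $F\cap D_n$ otherwise. So either $(x,y)\in\Sk$, or $\pi_n(x)$ and $\pi_n(y)$ lie in $F\cap D_n$ for all $n\ge m$. Since $F$ is finite, $F\cap D_n\subset Z$ for large $n$. The points $\pi_n(x)$ and $\pi_n(y)$ are $\Sk$-equivalent to $x$ and $y$, so (ii) follows. \qed

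{\it Proof of Theorem \ref{affable}.} Let $T$ be an aperiodic homeomorphism of $X$. An open set which meets every minimal set meets every forward and every backward orbit. By compactness, it contains a clopen set with the same property. For a clopen set $A$, the closed sets
\begin{equation}\label{wander}
\{x\in A:\ T^kx\notin A\ \mbox{for all}\ k>0\},\qquad\{x\in A:\ T^kx\notin A\ \mbox{for all}\ k<0\}
\end{equation}
miss all minimal sets. There are countably many such sets.

We can therefore choose clopen sets $X=Y_0\supset Y_1\supset\cdots$, each meeting every orbit, such that $Y_n$ misses the $n$-th set (\ref{wander}). By aperiodicity we can also make $Y_n,TY_n,\ldots,T^nY_n$ disjoint, as in \cite{Med06}. Namely, partition $Y_n$ into clopen pieces with this property, go through the pieces in order, and delete from each the points within $n$ iterates of a point already kept. The closed set $Y=\bigcap_nY_n$ meets every orbit at most once, and each of its points is recurrent in both directions.

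Map each point of $Y_{n-1}$ to the first point of its backward orbit, starting with the point itself, which lies in $Y_n$. These maps are surjective local homeomorphisms, so (\ref{kernel}) defines an AF relation $\Ek$. Its classes are the orbits which miss $Y$ and the half-orbits
$$
\{T^ky:\ k\ge0\},\qquad\{T^ky:\ k<0\},\qquad y\in Y.
$$
By recurrence, each of these half-orbits has no isolated points and is dense in the orbit of $y$. Every clopen neighborhood of $Y$ contains some $Y_n$, and so is a complete section for $\Ek$.

By recurrence and compactness, there are continuous integer functions $0<k_1<k_2<\cdots$ on $Y$ such that $\gamma_j(y)=T^{k_j(y)}y$ is within distance $1/j$ of $y$. Put $\gamma_0(y)=T^{-1}y$ and
$$
Z=Y\cup\bigcup_{j\ge0}\gamma_j(Y).
$$
This is a disjoint union of sparse sets, and it satisfies the assumptions of Lemma \ref{split}. Let $\Sk$ be the resulting relation. Then $\Ek$ is generated by $\Sk$ and the pairs $(y,\gamma_jy)$ with $j\ge1$. The orbit relation of $T$ is generated by $\Sk$ and the pairs $(y,\gamma_jy)$ with $j\ge0$.

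Define a homeomorphism $\psi:Z\to Z\setminus\gamma_0(Y)$ by $\psi(y)=y$ and $\psi(\gamma_jy)=\gamma_{j+1}y$. By Lemma \ref{split}, both sets are sparse for $\Sk$, and $\psi$ preserves the closures of $\Sk$-classes. The extension of $\psi$ given by Lemma \ref{krieger} carries the orbit relation of $T$ onto $\Ek$. \qed

\section{Applications and Examples}

\subsection{Clopen values sets}

Let $\Rk$ be a relation as in Theorem \ref{main}. Call an ergodic $\sigma$-finite invariant measure {\it regular} if it is positive and finite on some clopen set. Suppose that, up to constant multiples, there are finitely many regular measures $\nu_1,\ldots,\nu_k$. Put $\nu=(\nu_1,\ldots,\nu_k)$, and define
$$
S(\nu)=\{\nu(A):\ A\ \mbox{clopen}\}\subset[0,\infty]^k .
$$
Let $\Sigma(\nu)$ be the set of all finite sequences $(\nu(A_1),\ldots,\nu(A_l))$, where $A_1,\ldots,A_l$ is a clopen partition of $X$. It determines $S(\nu)$.

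The next theorem extends the classification of uniquely ergodic minimal systems by their clopen values sets \cite{GPS95}. The back-and-forth argument at the end of its proof is the one used by Akin \cite{Akin} for a single finite measure.

\begin{theorem}\label{values}
Let $\Rk,\Rk'$ be relations as in Theorem \ref{main}, each with finitely many regular measures up to constant multiples. They are orbit equivalent if and only if these measures can be numbered and normalized so that $\Sigma(\nu)=\Sigma(\nu')$. If each relation has a unique minimal component, this condition can be replaced by $S(\nu)=S(\nu')$.
\end{theorem}

{\it Proof.} Necessity is clear. For sufficiency we may assume, by Theorem \ref{affable}, that both relations are AF.

If $U$ is clopen, every ergodic $\Rk|_U$-invariant probability measure extends to a regular measure. Hence every $\Rk|_U$-invariant probability measure is a non-negative combination of the restrictions of those $\nu_j$ which are finite on $U$.

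For a clopen set $A$, let $I(A)=\{j:\nu_j(A)>0\}$. We claim that $A\subset\Rk(B)$ if and only if $I(A)\subset I(B)$. One direction is clear. Conversely, suppose that the closed $\Rk|_A$-invariant set $A\setminus\Rk(B)$ is non-empty. It carries an invariant probability measure, obtained as in Lemma \ref{GW}, and hence an ergodic one. This gives an element of $I(A)\setminus I(B)$.

It follows that $\nu(A)=\nu(B)$ if and only if $A\approx_\Rk B$. Indeed, if $\nu(A)=\nu(B)$, then $\Rk(A)=\Rk(B)$. An invariant measure is then either infinite on both sets, or finite on $A\cup B$, where it is a combination of the $\nu_j$. By Theorem \ref{main}, it is enough to find a homeomorphism $f$ with $\nu'(fA)=\nu(A)$ for all clopen $A$.

Call a non-empty clopen set $A$ {\it irreducible} if $I(A)$ is not a union of strictly smaller sets of the form $I(B)$. This property depends only on $\nu(A)$ and $S(\nu)$. If $I(A)$ is such a union $\bigcup I(B_j)$, then $A\subset\bigcup\Rk(B_j)$, so $A$ splits into clopen pieces with smaller sets $I$. By induction, every non-empty clopen set has a partition into irreducible sets, whose diameters may be taken as small as we wish.

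Next, let $A$ be irreducible, and let $\nu(A)=\nu(B_1)+\cdots+\nu(B_l)$ with $B_j$ clopen. We show that $A$ has a clopen partition $A_1,\ldots,A_l$ with $\nu(A_j)=\nu(B_j)$. By irreducibility we may assume $I(B_1)=I(A)$. Let $U=A\cup\bigcup B_j$ and $g=1_A-\sum_{j\ge2}1_{B_j}$. For every invariant probability measure $\mu$ on $U$ we have $\int g\,d\mu=\mu(B_1)>0$. By Lemma \ref{GW}, there are injective local maps of $B_2,\ldots,B_l$ onto disjoint sets $A_2,\ldots,A_l\subset A$ whose complement $A_1$ in $A$ satisfies $\Rk(A_1)=\Rk(A)$. A measure $\nu_j$ which is finite on $A$ agrees on $A_1$ and $B_1$ by subtraction. The other measures are infinite on both sets.

Now take a partition of $X$ into irreducible sets. Since $\Sigma(\nu)=\Sigma(\nu')$, there is a partition of $X'$ with the same values, and its atoms are irreducible too. Refine one of the two partitions into small irreducible sets, and copy the refinement to the other space by the preceding paragraph. Alternating between the two spaces, we obtain $f$ in the limit.

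Finally, if there is a unique minimal component, then every clopen set meeting it is a complete section, so $X$ is irreducible. Also $\nu(X)$ is the largest element of $S(\nu)$. We may then start from the trivial partitions, and only the equality $S(\nu)=S(\nu')$ is used. \qed

\subsection{Stationary diagrams and substitutions}

Consider a stationary Bratteli diagram with aperiodic tail equivalence relation, telescoped so that the non-zero diagonal blocks of the Frobenius normal form of its incidence matrix are primitive. By \cite[Theorems 3.8 and 4.3]{BKMS}, there is exactly one regular measure, up to a constant multiple, for each non-zero diagonal block. It is the extension of the measure given by the Perron-Frobenius eigenvector of that block. Thus Theorem \ref{values} classifies these diagrams.

The theorem also applies to the system of every aperiodic substitution $\sigma$ such that $|\sigma^n(a)|\to\infty$ for all letters $a$. Such a system is conjugate to the Vershik map of a stationary diagram \cite{BKM}. Its orbit relation differs from tail equivalence on finitely many orbits only, so it again has finitely many regular measures.

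\myexample Let $B(p,q,r)$ be the stationary diagram which has single edges from the top vertex and, between consecutive levels, $p$ edges from vertex $1$ to vertex $1$, $r$ edges from $1$ to $2$, and $q$ edges from $2$ to $2$. Assume $2\le q\le p$ and $r\ge1$. The diagram $B(2,2,1)$ is one of the two examples in \cite[Section 5.1]{BKMS}.

There are two regular measures. The first is the probability measure on the unique minimal component. The second gives mass $q^{1-n}$ to a cylinder of length $n$ ending at vertex $2$, and infinite mass to each cylinder ending at vertex $1$. Hence
$$
S(\nu)=\{(a,\infty):\ a\in\Z[1/p],\ 0<a\le1\}\ \cup\ \{(0,b):\ b\in\Z[1/q],\ b\ge0\}.
$$
By Theorem \ref{values}, the diagrams $B(p,q,r)$ and $B(p',q',r')$ have orbit equivalent tail relations if and only if $p$ and $p'$ have the same prime divisors, and so do $q$ and $q'$. The entry $r$ plays no role, and the entry $q$ is seen only by the infinite measure.

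\myremark Theorem \ref{main} allows tail equivalence relations with finite classes, but the proof of Theorem \ref{affable} uses aperiodicity. We do not know whether Theorem \ref{main} holds for homeomorphisms with periodic points, or for free non-minimal actions of $\Z^d$ with $d\ge2$. By Theorem \ref{AF}, in each case it would be enough to show that the orbit relation is orbit equivalent to some tail equivalence relation.

\end{document}
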